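# Gårding inequalities and convergence rates in the homogenisation of nonconvex integral functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Gårding-type inequality is established for almost minimisers of periodic or random integral functionals with quadratic growth. The integrand is semiconcave and is subject to no convexity condition. We deduce that the cell formula converges at an algebraic rate at every strain where the homogenised energy is strongly quasiconvex. Such strains realise almost every macroscopic stress. Algebraic error estimates for macroscopically stable Dirichlet problems follow, extending those of Armstrong and Smart to nonconvex energies. A smooth, periodic, strongly polyconvex example shows that without macroscopic stability there may be no algebraic rate.

## 1. Introduction

The equilibria of a hyperelastic composite with microstructure of size $\varepsilon$ are found by minimising
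$$E_\varepsilon(u)=\int_U W(x/\varepsilon,Du)\,dx,\qquad u:U\subset\mathbb R^d\to\mathbb R^N,$$
where $W$ is periodic or random in its first argument. Frame indifference rules out convexity of $W(x,\cdot)$, and models of phase transformations have several wells. As $\varepsilon\to0$, the functionals $E_\varepsilon$ $\Gamma$-converge to $\bar E(u)=\int_U\bar W(Du)$. Here $\bar W(A)$ is the limit, over growing cubes $Q$, of the cell energies
$$\nu(Q,A)=\inf_{\phi\in H^1_0(Q;\mathbb R^N)}\frac1{|Q|}\int_QW(x,A+D\phi)\,dx.\tag{1.1}$$
This is due to Braides [5] and Müller [17] for periodic media, and to Dal Maso and Modica [7] and Messaoudi and Michaille [16] for convex and nonconvex random media respectively. These results give no rate. Müller also showed that a composite may buckle over many periods, so that the speed of convergence in (1.1) is a problem even in the periodic case.

For uniformly convex integrands with a finite range of dependence, Armstrong and Smart [2] proved an algebraic rate by pairing $\nu$ with a dual quantity. Their work was extended to monotone equations in [1], and optimal rates for monotone systems were obtained in [10]. Convex duality, however, only detects the convex envelope of $\bar W$. For nonconvex energies, Neukamm and Schäffner [18, 19] obtained rates for periodic composites of sufficient regularity at strains close to the rotations. With Varga, they treated random laminates in the same regime [20]. In these works the problem is reduced to a convex one. To our knowledge, it has remained open whether an algebraic rate holds when no such reduction is available.

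A substitute for uniform convexity was developed in another context by Koumatos and Vikelis [13], following Koumatos and Spirito [12]. For gradients and quadratic growth, their Gårding inequality states that if $F$ is strongly quasiconvex and the background $\bar U$ is continuous, then
$$c\int|D\varphi|^2\le\int\big[F(\bar U+D\varphi)-F(\bar U)-DF(\bar U)\cdot D\varphi\big]+C\|D\varphi\|_{H^{-1}}^2 .$$
Thus $F$ behaves like a convex function up to a weak norm. They absorb this norm by Grönwall's inequality and obtain weak-strong uniqueness for conservation laws.

Here we carry this idea over to homogenisation, with the logarithm of the length scale in the role of time. Let $S_h$ denote averaging over cubes of side $h$, and let $u$ almost minimise $E_\varepsilon$. If $\bar W$ is strongly quasiconvex, we prove for $\varepsilon\ll h\le\ell\ll1$ that, up to small errors,
$$c\|S_hDu-S_\ell S_hDu\|_{L^2}^2\le E_\varepsilon(u)-\bar E(S_\ell S_hu)+C\big(\beta_u(h)+\beta_u(\ell)\big),\tag{1.2}$$
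see Theorem 1. The left-hand side measures all oscillations of $Du$ with wavelengths between $h$ and $\ell$. The penalties are squared weak norms, concentrated at the two ends of this range. Widman's hole-filling argument [22] therefore produces a scale at which $Du$ hardly oscillates. This is the content of Section 3.

In Section 4 we prove that (1.1) converges algebraically at each $A$ where $\bar W$ is strongly quasiconvex, see Theorem 2. Nothing is required of $\bar W$ at other strains. For every integrand in our class, these strains realise almost every stress. It is known that homogenisation can destroy strong ellipticity [11], and Theorem 3 shows that the algebraic rate can be lost as well, even for strongly polyconvex $W$. In Section 5 we estimate energies, deformations and stresses in Dirichlet problems, with the stochastic integrability of [2]. Section 2 collects the assumptions and two auxiliary estimates, which are proved in the Appendix.

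We also use some other known ideas. Averaging a localisation over all translates is the sliding method of [6]. Kristensen and Mingione [14] summed a Caccioppoli inequality over scales to bound the singular set of Lipschitz minimisers of quasiconvex integrals; see [8] for the removal of the Lipschitz assumption. The iteration in Theorem 3 is a real-space version of the one used by Rüland and Tribuzio [21] for the singularly perturbed Tartar square.

## 2. Preliminaries

### 2.1. The integrands

Let $d\ge2$, $N\ge1$ and $\mathbb M=\mathbb R^{N\times d}$. Cubes are parallel to the axes, and $Q_h(x)=x+(-h/2,h/2)^d$. We write $\langle F\rangle_Q$ for the mean of $F$ over $Q$, and set $S_hF(x)=\langle F\rangle_{Q_h(x)}$ and $S_0F=F$. The norm of $L^2(\mathbb R^d)$ is denoted by $\|\cdot\|$.

We assume that $W:\mathbb R^d\times\mathbb M\to\mathbb R$ is a random Carathéodory function such that, for a fixed $\Lambda\ge1$:

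- **(H1)** $\Lambda^{-1}|\xi|^2-\Lambda\le W(x,\xi)\le\Lambda(1+|\xi|^2)$;
- **(H2)** $\xi\mapsto W(x,\xi)-\Lambda|\xi|^2$ is concave;
- **(H3)** the law of $W$ is invariant under translations by $\mathbb Z^d$;
- **(H4)** the restrictions of $W$ to $G\times\mathbb M$ and $G'\times\mathbb M$ are independent if $\operatorname{dist}(G,G')\ge1$.

Deterministic periodic integrands satisfy (H3) and (H4). Multiwell energies $\operatorname{dist}^2(\xi,K(x))$ with uniformly bounded wells satisfy (H1) and (H2).

If $F:\mathbb M\to\mathbb R$ satisfies (H1) and (H2), then at each $\xi$ it has a supergradient $\sigma$, and
$$F(\xi+P)\le F(\xi)+\sigma\cdot P+\Lambda|P|^2,\qquad|\sigma|\le C(1+|\xi|),\tag{2.1}$$
$$|F(\xi)-F(\xi')|\le C(1+|\xi|+|\xi'|)|\xi-\xi'|.\tag{2.2}$$
Define $\bar W(B)=\inf_{n\in\mathbb N}\mathbb E\,\nu((0,n)^d,B)$. Both $\nu(Q,\cdot)$ and $\bar W$ inherit (H1) and (H2).

Let $Q$ have side $r\ge1$ and let $Q'$ have side in $[r+1,r+2]$. An integer translate of $Q'$ contains $Q$. Extending test functions by zero, we obtain
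$$\mathbb E\,\nu(Q',B)\le\mathbb E\,\nu(Q,B)+C(1+|B|^2)/r,\tag{2.3}$$
and in particular
$$\bar W(B)\le\mathbb E\,\nu(Q,B)+C(1+|B|^2)/r.\tag{2.4}$$
Together with a tiling by lattice cubes, this shows that $\mathbb E\,\nu(Q,B)\to\bar W(B)$ as $r\to\infty$.

From the qualitative theory we use only that $\bar W$ is quasiconvex, and hence rank-one convex [16, 17]. It follows that $D\bar W$ is Lipschitz, cf. [3]. Indeed, after mollification, $2\Lambda I-D^2\bar W$ is positive semidefinite with diagonal entries at most $2\Lambda$.

### 2.2. Stable strains

**Definition 1.** For $c_0>0$, let $\mathcal S(c_0)$ be the closed set of all $A\in\mathbb M$ such that
$$\int_Q\big[\bar W(A+D\phi)-\bar W(A)\big]\ge c_0\int_Q|D\phi|^2$$
for all cubes $Q$ and all $\phi\in H_0^1(Q;\mathbb R^N)$. We call $A$ *stable* if it belongs to some $\mathcal S(c_0)$.

**Lemma 1.** *For almost every $\Sigma\in\mathbb M$, the function $B\mapsto\bar W(B)-\Sigma\cdot B$ has a unique minimiser $A$, and $A$ is stable. In particular $D\bar W(A)=\Sigma$.*

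*Proof.* The Legendre transform $\bar W^*$ is convex and has quadratic growth. By Alexandrov's theorem it has a second-order expansion at almost every $\Sigma$. At such a point there are $A$ and $L>0$ with
$$\bar W^*(\Sigma+P)\le\bar W^*(\Sigma)+A\cdot P+L|P|^2\quad\text{for all }P.$$
Insert this in $\bar W(B)\ge(\Sigma+P)\cdot B-\bar W^*(\Sigma+P)$ and optimise in $P$ to get
$$\bar W(B)-\Sigma\cdot B+\bar W^*(\Sigma)\ge|B-A|^2/(4L).$$
The left-hand side attains the value zero, necessarily at $A$. Taking $B=A+D\phi$ and integrating gives $A\in\mathcal S(1/(4L))$. ∎

**Remark 1.** For $t\ge1$, the integrand $t^{-2}W(x,t\xi)$ satisfies (H1)–(H4) with the same $\Lambda$, and its set of $c_0$-stable strains is $t^{-1}\mathcal S(c_0)$. Hence an estimate for cell energies with $|A|\le1$ extends to all $A$ with a factor $1+|A|^2$.

### 2.3. Almost minimisers and fluctuations

Fix a bounded Lipschitz domain $U$, numbers $\tau\in(0,1]$ and $K\ge1$, and boundary data $g$ with $\|g\|_{H^{1+\tau}(\mathbb R^d)}\le K$. Maps in $g+H^1_0(U)$ are extended by $g$ to $\mathbb R^d$. Let $m_\varepsilon$ and $\bar m$ be the infima of $E_\varepsilon$ and $\bar E$ over this class.

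For $\delta\in[0,1]$, a *$\delta$-minimiser* is a map whose energy is within $\delta$ of the infimum. A *stress* of $u$ is a measurable field $\sigma$ on $\mathbb R^d$ such that $\sigma(x)$ is a supergradient of $W(x/\varepsilon,\cdot)$ at $Du(x)$.

The constants $c,C>0$ and $\gamma\in(0,1)$ are deterministic. They depend only on $d,N,\Lambda,U,\tau,K$, and on $c_0$ and $s$ where these appear. The exponent $\gamma$ is decreased finitely many times.

**Lemma 2.** *Let $u$ be a $\delta$-minimiser for any integrand satisfying (H1). Then $\|Du\|\le C$, and for every measurable $G\subset\mathbb R^d$,*
$$\int_G|Du|^2\le C(|G|^\gamma+\delta).\tag{2.5}$$

By Jensen's inequality, (2.5) also holds for $S_h|Du|$ and $S_\ell S_hDu$. We mostly apply it to the layers $\Gamma_h=\{x\in\mathbb R^d:\operatorname{dist}(x,\partial U)<h\}$, which have measure $O(h)$.

To restore boundary values, let $\zeta_\ell=\min\{1,\operatorname{dist}(\cdot,U^c)/\ell\}$. For $w=S_\ell S_hu$ with $0\le h\le\ell\le1$, set
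$$w^\partial=u+\zeta_\ell(w-u)\in g+H_0^1(U).$$
We have $\|w-u\|_{L^2(\Gamma_\ell)}\le C\ell\|Du\|_{L^2(\Gamma_{C\ell})}$ and $\|S_\ell S_hDg-Dg\|\le C\ell^\tau$. Hence
$$\|w^\partial-u\|\le C\ell,\qquad\|Dw^\partial-Dw\|^2+|\bar E(w^\partial)-\bar E(w)|\le C(\ell^\gamma+\delta).\tag{2.6}$$

The next lemma is the only place where (H4) is used.

**Lemma 3.** *There is $\kappa=\kappa(d,N,\Lambda)\in(0,1)$ with the following property. For cubes $Q$ of side $r\ge1$, set*
$$Z(Q)=\sup_{|B|\le r^\kappa}|\nu(Q,B)-\mathbb E\,\nu(Q,B)|,\qquad\mathcal Z(r)=\int_UZ(Q_r(x/\varepsilon))\,dx.$$
*Then $\mathbb EZ(Q)\le Cr^{-\kappa}$. Moreover, if $\varepsilon r\le1$, then*
$$\mathbb P[\mathcal Z(r)>Cr^{-\kappa}]\le C\exp(-c\,\varepsilon^{-d}r^{-d-6}).$$

## 3. A Gårding-type inequality for heterogeneous energies

### 3.1. Harmonic decomposition

Let $v\in H^1(\mathbb R^d;\mathbb R^N)$ and $h>0$. On each cube $Q_h(x)$ we write
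$$Dv=S_hDv(x)+D\phi_x+D\psi_x,\tag{3.1}$$
where $\phi_x\in H^1_0(Q_h(x))$ and $\psi_x$ is harmonic. The last two terms have mean zero, and all three are orthogonal in $L^2(Q_h(x))$. The penalty in our inequality is
$$\beta_v(h)=\int_{\mathbb R^d}\min\Big\{h|k|,\frac1{h|k|}\Big\}\,|\widehat{Dv}(k)|^2\,dk .$$
At frequencies above $1/h$, it is the square of a scaled $H^{-1/2}$ norm of $Dv$.

**Lemma 4.** *It holds that $\displaystyle\int_{\mathbb R^d}\langle|D\psi_x|^2\rangle_{Q_h(x)}\,dx\le C\beta_v(h)$.*

*Proof.* By scaling and density, assume that $h=1$ and that $v$ is a scalar Schwartz function. The map $Tv=D\psi_0$ is linear and bounded from $H^1(Q_1(0))$ to $L^2(Q_1(0))$. Let $\chi_k(y)=e^{ik\cdot y}$. Plancherel's theorem in $x$ shows that the integral equals
$$\int|\hat v(k)|^2\,\|T\chi_k\|_{L^2(Q_1(0))}^2\,dk.$$
By orthogonality, $\|T\chi_k\|^2_{L^2}$ is at most the variance of $D\chi_k$ on the cube, which is $O(|k|^4)$.

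It is also at most the Dirichlet energy of any function with the boundary values of $\chi_k$. For $|k|\ge1$, cut $\chi_k$ off outside a boundary layer of width $1/|k|$. This gives the bound $C|k|$, and the lemma follows. ∎

We note that $S_h$ has the symbol $\mathsf m(hk)$, where $\mathsf m(k)=\prod_i\frac{\sin(k_i/2)}{k_i/2}$, and that
$$-\tfrac12\le\mathsf m\le1,\qquad\mathsf m(k)\ge c\ \text{ for }|k|\le1,\qquad1-\mathsf m(k)\ge c\ \text{ for }|k|\ge1.\tag{3.2}$$

### 3.2. The inequality

We consider two forms of macroscopic stability. The first concerns the material and the second a single solution.

- **(Sa)** $\mathcal S(c_0)=\mathbb M$.
- **(Sb)** $Dg\in\mathcal S(c_0)$ a.e. in $U$, and $\bar E(v)-\bar E(g)\ge c_0\|Dv-Dg\|^2$ for all $v\in g+H^1_0(U)$.

Condition (Sb) holds whenever $g(x)=Ax$ on $U$ with $A\in\mathcal S(c_0)$.

**Theorem 1.** *Let $u$ be a $\delta$-minimiser of $E_\varepsilon$ and let $\varepsilon\le h\le\ell\le1$. Either assume (Sa) and set $w=S_\ell S_hu$, or assume (Sb) and set $w=g$. Then*
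$$c\|S_hDu-Dw\|^2\le E_\varepsilon(u)-\bar E(w)+C\big(\beta_u(h)+\beta_u(\ell)\big)+\mathcal Z(h/\varepsilon)+C\big(\ell^\gamma+(\varepsilon/h)^\gamma+\delta\big).$$

The proof has two components. The first passes from $E_\varepsilon$ to $\bar E$ and needs no stability. It is essential that its error is linear in $\beta_u$.

**Proposition 1.** *Let $u$ be a $\delta$-minimiser of $E_\varepsilon$ with stress $\sigma$. Let $\varepsilon\le h\le1$, $r=h/\varepsilon$ and $\nu_x=\nu(Q_r(x/\varepsilon),\cdot)$. Then, for all $P\in L^2(U;\mathbb M)$,*
$$\int_U\nu_x(S_hDu+P)\le E_\varepsilon(u)+\int_U\big(S_h\sigma\cdot P+\Lambda|P|^2\big)+C\big(\beta_u(h)+h^\gamma+\delta\big).\tag{3.3}$$
*Moreover,*
$$\bar E(S_hu)+c\int_U|S_h\sigma-D\bar W(S_hDu)|^2\le E_\varepsilon(u)+\mathcal Z(r)+C\big(\beta_u(h)+h^\gamma+r^{-\gamma}+\delta\big).\tag{3.4}$$

The second is a scale-explicit counterpart of the inequality in [13], in which the background is an average of the map itself.

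**Proposition 2.** *Assume (Sa). Let $u$ be a $\delta$-minimiser of $E_\varepsilon$ or of $\bar E$, let $0\le h\le\ell\le1$, and set $v=S_hu$. Then*
$$c\|Dv-S_\ell Dv\|^2\le\bar E(v)-\bar E(S_\ell v)+C\big(\beta_u(\ell)+\ell^\gamma+\delta\big).$$

*Proof of Theorem 1.* Under (Sa), combine (3.4) with Proposition 2. Under (Sb), apply the growth condition to $(S_hu)^\partial$. By (2.6),
$$\tfrac{c_0}2\|S_hDu-Dg\|^2\le\bar E(S_hu)-\bar E(g)+C(h^\gamma+\delta),$$
and (3.4) again gives the result. ∎

*Proof of Proposition 1.* Write $b=h^\gamma+\delta$ and decompose $u$ as in (3.1).

**Step 1. Testing the cell problems.** Use $\phi_x$, rescaled, as a test function for $\nu_x$. On $Q_h(x)$ we have
$$S_hDu(x)+P(x)+D\phi_x=Du+P(x)-D\psi_x.$$
Since $D\psi_x$ has mean zero, (2.1) gives
$$\nu_x(S_hDu(x)+P(x))\le\big\langle W(\cdot/\varepsilon,Du)-\sigma\cdot D\psi_x+\Lambda|D\psi_x|^2\big\rangle_{Q_h(x)}+S_h\sigma(x)\cdot P(x)+\Lambda|P(x)|^2.$$
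Integrate over $x\in U$. By Fubini's theorem and (2.5), the term containing $W$ contributes $E_\varepsilon(u)+O(b)$. In view of Lemma 4, (3.3) reduces to
$$I:=-\int_U\langle\sigma\cdot D\psi_x\rangle_{Q_h(x)}\,dx\le C(\beta_u(h)+b).\tag{3.5}$$

**Step 2. The average of the corrections is a gradient.** Extend each $\phi_x$ by zero and define
$$\Psi=u-S_hS_hu-h^{-d}\int_{\mathbb R^d}\phi_x\,dx.$$
Since $y\in Q_h(x)$ if and only if $x\in Q_h(y)$, we find that
$$D\Psi(y)=h^{-d}\int_{Q_h(y)}\big[Du(y)-S_hDu(x)-D\phi_x(y)\big]dx=h^{-d}\int_{Q_h(y)}D\psi_x(y)\,dx.$$
Thus $\|D\Psi\|^2\le C\beta_u(h)$, by Jensen's inequality and Lemma 4.

On $Q_h(x)$, the $L^2$ norms of $D\psi_x$, $D\phi_x$ and $h^{-1}\phi_x$ are bounded by a constant times that of $Du$. Consequently
$$\int_{\Gamma_h}\big(|D\Psi|^2+h^{-2}|\Psi|^2\big)\le C\int_{\Gamma_{Ch}}|Du|^2\le Cb.\tag{3.6}$$

Both $I$ and $-\int_U\sigma\cdot D\Psi$ are integrals of $-h^{-d}\sigma(y)\cdot D\psi_x(y)$ over pairs with $y\in Q_h(x)$. The first is restricted to $x\in U$ and the second to $y\in U$. The two domains differ only where $x,y\in\Gamma_{Ch}$. Using $|\sigma|\le C(1+|Du|)$ and then (3.6), we obtain
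$$I=-\int_U\sigma\cdot D\Psi+O(b)=-\int_U\sigma\cdot D(\zeta_h\Psi)+O(b).$$
The map $u+\zeta_h\Psi$ is admissible. Hence, by (2.1),
$$-\delta\le E_\varepsilon(u+\zeta_h\Psi)-E_\varepsilon(u)\le\int_U\sigma\cdot D(\zeta_h\Psi)+\Lambda\|D(\zeta_h\Psi)\|^2 .$$
The last term is at most $C(\beta_u(h)+b)$. This proves (3.5) and (3.3).

**Step 3. Passing to $\bar W$.** Let $L$ be a Lipschitz constant of $D\bar W$. Choose
$$P=\frac{D\bar W(S_hDu)-S_h\sigma}{2(L+\Lambda)},\qquad B=S_hDu+P.$$
By (2.4), (H1) and the definition of $Z$,
$$\nu_x(B)\ge\bar W(B)-Z(Q_r(x/\varepsilon))-C(1+|B|^2)\big(r^{-1}+\mathbf 1_{\{|B|>r^\kappa\}}\big).$$
We have $|B|\le C(1+S_h|Du|)$, so $U\cap\{|B|>r^\kappa\}$ has measure at most $Cr^{-2\kappa}$. By (2.5), the last error term has integral $O(r^{-\gamma}+\delta)$ over $U$. Finally,
$$\bar W(B)\ge\bar W(S_hDu)+D\bar W(S_hDu)\cdot P-L|P|^2.$$
Inserting these bounds in (3.3) gives (3.4). ∎

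*Proof of Proposition 2.* Decompose $v$ as in (3.1) on $Q=Q_\ell(x)$, and write $B=S_\ell Dv(x)$. By (Sa) and (2.1),
$$\begin{aligned}c_0\langle|D\phi_x|^2\rangle_Q&\le\langle\bar W(Dv-D\psi_x)\rangle_Q-\bar W(B)\\&\le\langle\bar W(Dv)\rangle_Q-\bar W(B)-\big\langle(D\bar W(Dv)-D\bar W(B))\cdot D\psi_x\big\rangle_Q+\Lambda\langle|D\psi_x|^2\rangle_Q,\end{aligned}$$
where we used $\langle D\psi_x\rangle_Q=0$. As $D\bar W$ is Lipschitz, orthogonality and Young's inequality yield
$$\tfrac{c_0}2\langle|Dv-B|^2\rangle_Q\le\langle\bar W(Dv)\rangle_Q-\bar W(B)+C\langle|D\psi_x|^2\rangle_Q.$$
Integrate over $x\in U$. By Lemma 4, (2.5) and $\beta_v\le\beta_u$, the right-hand side is then bounded as in the statement.

On the left we may integrate over all of $\mathbb R^d$ instead. Indeed, the points of $\Gamma_{C\ell}$ contribute $O(\ell^\gamma+\delta)$. For the other points of $U^c$ we have $v=S_hg$ on $Q$, and they contribute $O(\ell^{2\tau})$. It remains to note that, by (3.2),
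$$\int_{\mathbb R^d}\langle|Dv-S_\ell Dv(x)|^2\rangle_{Q_\ell(x)}dx=\int(1-\mathsf m(\ell k)^2)|\widehat{Dv}|^2dk\ge\tfrac13\|Dv-S_\ell Dv\|^2.\qquad∎$$

### 3.3. Absorbing the penalty

The next lemma plays the part of Grönwall's inequality.

**Lemma 5.** *Let $u\in H^1(\mathbb R^d;\mathbb R^N)$ with $\|Du\|\le C_0$, let $h_j=2^jh_0$ for $j\in\mathbb Z$, and let $X\ge0$. Suppose that*
$$\|(1-S_{h_j})S_{h_{-j}}Du\|^2\le C_0\big(\beta_u(h_{-j})+\beta_u(h_j)+X\big)\quad\text{for }1\le j\le n.$$
*Then $\beta_u(h_0)\le C(2^{-\gamma n}+X)$, where $C$ and $\gamma$ depend only on $C_0$ and $d$.*

*Proof.* Set
$$\mu_i=\int_{\{1/2<h_i|k|\le1\}}|\widehat{Du}|^2,\qquad b_j=\sum_{i\in\mathbb Z}2^{-|i-j|}\mu_i,\qquad T_j=\sum_{|i|\le j}b_i.$$
Then $\mu_j\le b_j$, $\beta_u(h_j)\le2b_j$ and $T_n\le3C_0^2$. By (3.2), the hypothesis controls the sum of the $\mu_i$ with $-j\le i<j$. Therefore
$$\sum_{|i|\le j}\mu_i\le C(b_j+b_{-j}+X).$$
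Summing geometric series, we obtain
$$T_j\le3\sum_{|i|\le j}\mu_i+2(b_j+b_{-j})\le C_1(T_j-T_{j-1}+X)$$
for some $C_1>1$. Thus $T_{j-1}\le(1-C_1^{-1})T_j+X$. Iterate from $j=n$ down to $j=1$, and note that $T_0=b_0$. ∎

We use the following range of scales. For $r\ge4$ with $\varepsilon r^2\le1$, put
$$n=\lfloor\tfrac12\log_2r\rfloor,\qquad h_j=2^j\varepsilon r,\qquad\eta=\delta+r^{-\gamma}+(\varepsilon r^2)^\gamma+\sum_{j=0}^n\mathcal Z(2^{-j}r).\tag{3.7}$$
Then $\varepsilon\sqrt r\le h_j\le\varepsilon r^2$ for $|j|\le n$.

**Corollary 1.** *In the setting of Theorem 1, let $\mathcal D\ge0$. Suppose that $E_\varepsilon(u)\le\bar E(w)+\mathcal D$ for each of the pairs $(h,\ell)=(h_{-j},h_j)$, $1\le j\le n$. Then, for sufficiently small $\gamma$ in (3.7),*
$$\beta_u(h_0)\le C(\eta+\mathcal D).$$

*Proof.* Under (Sa), Theorem 1 gives the hypothesis of Lemma 5 with $X=\eta+\mathcal D$. It does so under (Sb) as well, because $\|(1-S_\ell)S_hDu\|\le2\|S_hDu-Dg\|+C\ell^\tau$. ∎

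## 4. An application to the cell formula: algebraic rates and their failure

**Theorem 2.** *Assume (H1)–(H4) and let $c_0>0$. There are $\alpha>0$ and $C$, depending only on $d,N,\Lambda,c_0$, such that*
$$\mathbb E\,|\nu(Q,A)-\bar W(A)|\le C(1+|A|^2)R^{-\alpha}$$
*for every $A\in\mathcal S(c_0)$ and every cube $Q$ of side $R\ge1$.*

By Lemma 1, this has a consequence which requires no stability assumption.

**Corollary 2.** *Assume (H1)–(H4). For almost every stress $\Sigma\in\mathbb M$, the cell formula converges at an algebraic rate at the unique minimiser of $B\mapsto\bar W(B)-\Sigma\cdot B$. The constant and the exponent may depend on $\Sigma$.*

*Proof of Theorem 2.* By Remark 1 and (H1), we may assume that $|A|\le1$ and $R\ge5$. Put $r=R-1$ and $U=Q_1(0)$. Let $g$ be the product of $Ax$ and a fixed smooth cut-off equal to one on $U$. Then (Sb) holds, $\bar E(g)=\bar W(A)$ and $m_\varepsilon=\nu(Q_{1/\varepsilon}(0),A)$.

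Let $\varepsilon\le r^{-2}$, let $u$ be an $\varepsilon$-minimiser of $E_\varepsilon$, and use (3.7) with $\delta=\varepsilon$. Set
$$X=\eta+|m_\varepsilon-\bar W(A)|.$$
Corollary 1 gives $\beta_u(h_0)\le CX$. Theorem 1 with $h=\ell=h_0$ then gives $\int_U|S_{h_0}Du-A|^2\le CX$. Using (3.3) with $P=0$, and (2.2) for $\nu_x$, we obtain
$$\int_U\nu(Q_r(x/\varepsilon),A)\,dx\le\bar W(A)+C(X+X^{1/2}).$$

This inequality no longer involves $u$. Take expectations and apply (2.3):
$$\mathbb E\,\nu(Q,A)\le\bar W(A)+C\big(r^{-1}+\mathbb EX+(\mathbb EX)^{1/2}\big).$$
Now let $\varepsilon\to0$ with $r$ fixed. Since $\mathbb Em_\varepsilon\to\bar W(A)$, Lemma 3 shows that $\mathbb E|m_\varepsilon-\bar W(A)|\to0$. The same lemma gives $\sum_{j=0}^n\mathbb E\mathcal Z(2^{-j}r)\le Cr^{-\kappa/2}$. Hence $\limsup\mathbb EX\le Cr^{-\gamma}$, and
$$\mathbb E\,\nu(Q,A)\le\bar W(A)+Cr^{-\gamma/2}.$$
The opposite bound is (2.4), and Lemma 3 controls the deviation of $\nu(Q,A)$ from its mean. ∎

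The stability of $\bar W$ cannot be omitted, nor can it be replaced by strong quasiconvexity of $W(x,\cdot)$.

**Theorem 3.** *For $d=2$ and $N=18$ there is a smooth, $\mathbb Z^2$-periodic integrand $W$ satisfying (H1) and (H2) such that*
$$\nu((0,R)^2,0)-\bar W(0)\ge\exp\big(-C\sqrt{\log R}\big)\quad\text{for all integers }R\ge2.$$
*Moreover, uniformly in $x$, the function $W(x,\cdot)$ is the sum of a uniformly convex function and a linear combination of $2\times2$ minors.*

*Proof.* **Step 1. The integrand.** Let
$$\mathcal T=\{\pm\operatorname{diag}(1,3),\ \pm\operatorname{diag}(-3,1)\}$$
be the Tartar square. Choose a smooth function $f$ on $\mathbb R^{2\times2}$ which has bounded second derivatives and is comparable to $\operatorname{dist}^2(\cdot,\mathcal T)$.

We consider maps $u=(v,z)$, where $v$ is $\mathbb R^2$-valued and $z$ has complex components $z^j_{ab}$ with $j,a,b\in\{1,2\}$. Write $\xi$ for $Dv$ and $p^j_{ab}\in\mathbb C^2$ for $Dz^j_{ab}$. Define
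$$W(x,\xi,p)=f(\xi)+M\,\Pi_x(\xi,p),\qquad\Pi_x(\xi,p)=\sum_{j,a,b}|p^j_{ab}-e^{2\pi ix_j}\xi_{ab}\,e_j|^2.$$
Then (H1) and (H2) hold. The combination of minors
$$q_x(p)=\operatorname{Re}\Big[e^{-2\pi i(x_1+x_2)}\sum_{a,b}\det(p^1_{ab},p^2_{ab})\Big]$$
equals $|\xi|^2$ on the subspace $\{\Pi_x=0\}$. Hence $q_x\ge\frac12|\xi|^2-C\Pi_x$. Choosing first $M_0$ and then $M$ large makes $W+M_0q_x$ uniformly convex.

The periodic functions $z^j_{ab}=\xi_{ab}e^{2\pi ix_j}/(2\pi i)$, cut off near the boundary of a large cube, show that $0\le\bar W(\xi,0)\le f(\xi)$. Each of the four matrices $\operatorname{diag}(\pm1,\pm1)$ is the midpoint of a rank-one segment joining another of them to a point of $\mathcal T$. By rank-one convexity, $\bar W(\cdot,0)$ vanishes at all four. Therefore $\bar W(0)=0$.

**Step 2. Short translations.** Let $u\in H^1_0((0,R)^2)$ have mean energy $\vartheta^2$. Extend $u$ periodically, and write $\|\cdot\|_*$ for the normalised $L^2$ norm on the torus. Put $F=Dv$ and
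$$\omega(t)=\sup_{|y|\le t}\|F(\cdot+y)-F\|_*.$$
The fields $\rho^j=Dz^j-e^{2\pi ix_j}F\otimes e_j$ satisfy $\|\rho^j\|_*\le C\vartheta$. Taking their curls, we find for the Fourier coefficients that
$$|k_2||\hat F(k)|\le(|k|+2\pi)|\hat\rho^1(k+2\pi e_1)|,\qquad|k_1||\hat F(k)|\le(|k|+2\pi)|\hat\rho^2(k+2\pi e_2)|.$$
Thus $\sum_k\min\{|k|^2,1\}|\hat F(k)|^2\le C\vartheta^2$, and so $\omega(1)\le C\vartheta$.

**Step 3. Long translations.** Either diagonal entry of a matrix in $\mathcal T$ determines that matrix, and $\|\operatorname{dist}(F,\mathcal T)\|_*\le C\vartheta$. Hence, for $j=1,2$,
$$\|F(\cdot+y)-F\|_*\le C\|F_{jj}(\cdot+y)-F_{jj}\|_*+C\vartheta.\tag{4.1}$$
Let $t>0$ and $L\ge1$. The quotient $t^{-1}(v_1(\cdot+te_1)-v_1)$ differs from $F_{11}$ by at most $\omega(t)$ in norm. Translating it by $t'e_2$ with $|t'|\le Lt$ changes it by at most $2L\|F_{12}\|_*\le CL\vartheta$. By (4.1), this translation changes $F$ by at most $C(\omega(t)+L\vartheta)$.

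The same argument with $v_2$ treats translations along $e_1$. We conclude that
$$\omega(Lt)\le C(\omega(t)+L\vartheta),$$
with $C$ independent of $L$ and $t$. Taking $L=R^{1/n}$ and iterating $n$ times gives $\omega(R)\le C^nR^{1/n}\vartheta$.

Since $F$ has mean zero, $\|F\|_*\le\omega(R)$. On the other hand, $\sqrt{10}\le\|F\|_*+C\vartheta$. Hence $\vartheta\ge C^{-n}R^{-1/n}$, and we choose $n=\lceil\sqrt{\log R}\,\rceil$. ∎

## 5. An application to Dirichlet problems: error estimates

We return to a general domain $U$ and general data $g$. Under (Sa), minimisers of $\bar E$ are not assumed to be unique or smooth.

**Theorem 4.** *Assume (H1)–(H4) and either (Sa) or (Sb), and let $0<s<d$. There are $\alpha>0$ and $C$, depending only on $d,N,\Lambda,U,\tau,K,c_0,s$, such that for each $\varepsilon\in(0,1]$ the following hold with probability at least $1-C\exp(-\varepsilon^{-s})$.*

*(i) The minimal energies satisfy $|m_\varepsilon-\bar m|\le C\varepsilon^\alpha$.*

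*(ii) For every $\delta$-minimiser $u$ of $E_\varepsilon$, with stress $\sigma$, there is $v\in g+H^1_0(U)$ such that*
$$\bar E(v)-\bar m+\|u-v\|_{L^2(U)}^2+\|\sigma-D\bar W(Dv)\|^2_{H^{-1}(U)}\le C(\varepsilon^\alpha+\delta).$$
*Under (Sb) one may take $v=g$.*

We first use Theorem 2 to construct competitors for $E_\varepsilon$.

**Lemma 6.** *Let $u$ be a $\delta$-minimiser of $E_\varepsilon$ or of $\bar E$, and let $0\le h\le\ell\le1$. Set $w=S_\ell S_hu$ under (Sa) and $w=g$ under (Sb). If $1\le\rho\le\ell/\varepsilon$, then*
$$m_\varepsilon\le\bar E(w)+\mathcal Z(\rho)+C\big(\varepsilon\rho/\ell+\rho^{-\gamma}+\ell^\gamma+\delta\big).$$

*Proof.* By averaging over translates, choose a grid of cubes of side $\varepsilon\rho$ such that $\sum_{Q\subset U}|Q|Z(Q/\varepsilon)\le\mathcal Z(\rho)$.

For each grid cube $Q\subset U\setminus\Gamma_\ell$, let $B_Q$ be a point of $\mathcal S(c_0)$ nearest to $\langle Dw\rangle_Q$. Since $Dw\in\mathcal S(c_0)$ a.e. in $U$,
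$$\sum_Q\int_Q|Dw-B_Q|^2\le2\sum_Q\int_Q|Dw-\langle Dw\rangle_Q|^2\le C\sup_{|y|\le\sqrt d\,\varepsilon\rho}\|Dw(\cdot+y)-Dw\|^2.\tag{5.1}$$
The right-hand side is at most $C(\varepsilon\rho/\ell)^2$ under (Sa) and at most $C\ell^{2\tau}$ under (Sb). In particular $\sum_Q|Q||B_Q|^2\le C$.

Discard the cubes with $|B_Q|>\rho^\kappa$. The part $G$ of $U$ not covered by the remaining cubes has measure at most $C(\ell+\rho^{-2\kappa})$. On each remaining cube, Theorem 2 provides $\phi_Q\in H^1_0(Q)$ with
$$\langle W(\cdot/\varepsilon,B_Q+D\phi_Q)\rangle_Q\le\bar W(B_Q)+Z(Q/\varepsilon)+C(1+|B_Q|^2)\rho^{-\gamma}.$$
We take $\phi_Q$ to have no more energy than the zero function, so that $\langle|D\phi_Q|^2\rangle_Q\le C(1+|B_Q|^2)$.

Now test $m_\varepsilon$ with $w^\partial+\sum_Q\phi_Q$, where $w^\partial=g$ under (Sb). By (2.5) and (2.6), the set $G$ contributes $O(\ell^\gamma+\rho^{-\gamma}+\delta)$ both to the energy of this map and to $\bar E(w)$. On the cubes, replace $Dw$ by $B_Q$ in both energies. By (2.2) and (5.1), this costs $O(\varepsilon\rho/\ell+\ell^\tau)$. ∎

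*Proof of Theorem 4.* By enlarging $C$, we may assume that $\varepsilon$ is small. Choose $\theta\in(0,1/4]$ with $d-\theta(d+6)>s$, and use (3.7) with $r=\varepsilon^{-\theta}$. By Lemma 3, outside an event of probability at most $C\exp(-\varepsilon^{-s})$,
$$\sum_{j=0}^n\mathcal Z(2^{-j}r)\le Cr^{-\kappa/2}.$$
We work outside this event, so that $\eta\le C(\varepsilon^\gamma+\delta)$. Lemma 6 with $\rho=2^{-n}r$ gives
$$m_\varepsilon\le\bar E(w)+C(\varepsilon^\gamma+\delta)\qquad\text{whenever }h_0\le\ell\le h_n\text{ and }0\le h\le\ell.\tag{5.2}$$

**Step 1. The lower bound.** Let $u$ be a $\delta$-minimiser of $E_\varepsilon$. By (5.2) and Corollary 1, $\beta_u(h_0)\le C(\varepsilon^\gamma+\delta)$. Set $v=(S_{h_0}u)^\partial$. Then (3.4), (2.6) and the Lipschitz continuity of $D\bar W$ give
$$\bar E(v)+c\int_U|S_{h_0}\sigma-D\bar W(Dv)|^2\le m_\varepsilon+C(\varepsilon^\gamma+\delta).\tag{5.3}$$
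Taking $\delta=\varepsilon$, we obtain $\bar m\le m_\varepsilon+C\varepsilon^\gamma$.

**Step 2. The upper bound.** We show that $m_\varepsilon\le\bar m+C\varepsilon^\gamma$. Under (Sb) this is (5.2) with $\delta=\varepsilon$.

Under (Sa), let $\bar u$ be an $\varepsilon$-minimiser of $\bar E$, and let $0<h\le\ell\le h_n$. Apply Proposition 2 with the pair of scales $(0,h)$, and then compare $\bar u$ with $(S_\ell S_h\bar u)^\partial$. This gives
$$\bar E(S_h\bar u)\le\bar m+C(\beta_{\bar u}(h)+\varepsilon^\gamma)\le\bar E(S_\ell S_h\bar u)+C(\beta_{\bar u}(h)+\varepsilon^\gamma).\tag{5.4}$$
Proposition 2 with the pairs $(h_{-j},h_j)$ now shows that $\bar u$ satisfies the hypothesis of Lemma 5 with $X=\varepsilon^\gamma$. Hence $\beta_{\bar u}(h_0)\le C\varepsilon^\gamma$, after decreasing $\gamma$. By (5.2) and the first inequality in (5.4),
$$m_\varepsilon\le\bar E(S_{h_0}\bar u)+C\varepsilon^\gamma\le\bar m+C\varepsilon^\gamma.$$
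This proves (i).

**Step 3. Deformations and stresses.** By (i) and (5.3), the nonnegative quantities $\bar E(v)-\bar m$ and $\int_U|S_{h_0}\sigma-D\bar W(Dv)|^2$ are at most $C(\varepsilon^\gamma+\delta)$. Moreover,
$$\|u-v\|+\|\sigma-S_{h_0}\sigma\|_{H^{-1}(U)}\le Ch_0\le C\varepsilon^{3/4}.$$
This proves (ii). Under (Sb) we also have $c_0\|Dv-Dg\|^2\le\bar E(v)-\bar m$, so $v$ may be replaced by $g$. ∎

**Remark 2.** If $W$ is uniformly convex, then so is $\bar W$. In that case (Sa) holds and $v$ may be replaced by the minimiser of $\bar E$. We thus recover algebraic energy and $L^2$ estimates as in [2], without duality. For affine data with a stable strain, Theorem 4 gives a version of Theorem 2 with overwhelming probability. It also shows that all finite-volume correctors are sublinear at an algebraic rate, even if they are not unique.

**Remark 3.** The growth condition in (Sb) is a global form of the conclusion of the sufficiency theorem in [13, Corollary 1], which derives it near a $C^1$ extremal from strong quasiconvexity and strong positivity of the second variation. As in [2], our exponent $\alpha$ is small, and we do not claim that it is optimal. Quadratic growth is used throughout, so energies that blow up as $\det Du\to0$ are not covered.

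## Appendix: Proofs of Lemmas 2 and 3

*Proof of Lemma 2.* We follow the truncation approach to higher integrability of Lewis [15]. Comparison with $g$ gives $\|Du\|\le C$. By Sobolev embedding, $\|Dg\|_{L^q}\le C$ for some $q>2$.

Let $\phi=u-g$ and $f_0=|D\phi|+|Dg|$, and let $f$ be the Hardy–Littlewood maximal function of $f_0$. Set $T(\lambda)=\int_{\{f>\lambda\}}f^2$, which is bounded by $C$.

For $\lambda\ge1$, Lipschitz truncation with zero boundary values (see [9]) provides $\phi_\lambda\in H_0^1(U)$ with $|D\phi_\lambda|\le C\lambda$ and $D\phi_\lambda=D\phi$ a.e. on $\{f\le\lambda\}$. Comparing $u$ with $g+\phi_\lambda$ and using (H1), we get
$$\int_{\{f>\lambda\}}f_0^2\le C\int_{\{f>\lambda\}}(\lambda^2+|Dg|^2)+C\delta\le C\big(\lambda^2|\{f>\lambda\}|+\lambda^{2-q}+\delta\big).$$
The maximal theorem, applied to $f_0\mathbf 1_{\{f_0>\lambda\}}$, gives $T(2\lambda)\le C\int_{\{f_0>\lambda\}}f_0^2$. Since $f_0\le f$, it follows that
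$$T(\lambda)\le C_1\big(\lambda^2|\{f>\lambda\}|+\lambda^{2-q}+\delta\big)$$
for some $C_1\ge1$. For any $L>1$ we also have
$$\lambda^2|\{f>\lambda\}|\le T(\lambda)-T(L\lambda)+L^{-2}T(\lambda).$$
Choosing $L^2=2C_1$, we obtain
$$T(L\lambda)\le\big(1-\tfrac1{2C_1}\big)T(\lambda)+\lambda^{2-q}+\delta.$$
Iteration yields $T(\lambda)\le C(\lambda^{-\gamma}+\delta)$. For $|G|\le1$, estimate (2.5) follows from $\int_G|Du|^2\le\lambda^2|G|+T(\lambda)$ with $\lambda=|G|^{-1/4}$. For $|G|>1$ it is immediate. ∎

*Proof of Lemma 3.* **Step 1. A single strain.** Let $|B|\le1$ and $r\ge4$. Divide $Q$ into $\lfloor\sqrt r\rfloor^d$ equal cubes, and shorten the side of each by one, keeping its centre. By (H4), the restrictions of $W$ to the resulting blocks $G_i$ are independent.

Let $\tilde W$ equal $W$ on the blocks and $|\xi|^2$ elsewhere, and let $\tilde\nu$ be its cell energy on $Q$ at $B$. The complement of the blocks has volume fraction $O(r^{-1/2})$. Lemma 2, rescaled and applied to almost minimisers for both integrands, gives $|\nu(Q,B)-\tilde\nu|\le Cr^{-\gamma}$.

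Let $\tilde\nu_i$ be the value obtained by resampling the block $G_i$. If $u$ is within $\delta$ of the infimum $\tilde\nu$, then
$$(\tilde\nu_i-\tilde\nu)_+\le\delta+Ct_i,\qquad t_i=|Q|^{-1}\int_{G_i}(1+|Du|^2).$$
By Lemma 2, $\sum_it_i\le C$ and $\max_it_i\le C(r^{-\gamma}+\delta)$. Letting $\delta\to0$, we find that $\sum_i(\tilde\nu_i-\tilde\nu)_+^2\le Cr^{-\gamma}$.

The Efron–Stein inequality [4] states that $\operatorname{Var}\tilde\nu\le\sum_i\mathbb E(\tilde\nu_i-\tilde\nu)_+^2$. Together with Remark 1, and with (H1) for $r<4$, it gives
$$\mathbb E|\nu(Q,B)-\mathbb E\,\nu(Q,B)|\le C(1+|B|^2)r^{-\gamma_0}$$
for all $B$ and all $r\ge1$, where $\gamma_0=\gamma_0(d,N,\Lambda)\in(0,1)$.

**Step 2. All strains.** Let $M=r^\kappa$, and take an $M^{-2}$-net of $\{|B|\le M\}$ with at most $CM^{3Nd}$ points. By (2.2) and Step 1,
$$\mathbb EZ(Q)\le CM^{-1}+CM^{3Nd+2}r^{-\gamma_0}.$$
The choice $\kappa=\gamma_0/(3Nd+3)$ proves the first assertion.

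**Step 3. Spatial averages.** Split $U$ by a grid of side $\varepsilon r$. Since $Z\le Cr^2$, this writes $\mathcal Z(r)$ as a sum of at most $C(\varepsilon r)^{-d}$ random variables with values in $[0,Cr^2(\varepsilon r)^d]$. By (H4) they fall into $3^d$ families, each consisting of independent variables. Hoeffding's inequality [4], applied to each family, yields
$$\mathbb P[\mathcal Z(r)>\mathbb E\mathcal Z(r)+t]\le C\exp\big(-ct^2r^{-4}(\varepsilon r)^{-d}\big).$$
Take $t=r^{-\kappa}\ge r^{-1}$. ∎

## References

[1] S. Armstrong and J.-C. Mourrat, Lipschitz regularity for elliptic equations with random coefficients, *Arch. Ration. Mech. Anal.* 219 (2016).

[2] S. Armstrong and C. Smart, Quantitative stochastic homogenization of convex integral functionals, *Ann. Sci. Éc. Norm. Supér.* 49 (2016).

[3] J. M. Ball, B. Kirchheim and J. Kristensen, Regularity of quasiconvex envelopes, *Calc. Var. PDE* 11 (2000).

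[4] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[5] A. Braides, Homogenization of some almost periodic coercive functional, *Rend. Accad. Naz. Sci. XL* 9 (1985).

[6] J. Conlon, E. Lieb and H.-T. Yau, The $N^{7/5}$ law for charged bosons, *Comm. Math. Phys.* 116 (1988).

[7] G. Dal Maso and L. Modica, Nonlinear stochastic homogenization and ergodic theory, *J. Reine Angew. Math.* 368 (1986).

[8] C. De Filippis, J. Kristensen, G. Mingione and A. Strong, The singular set of minima of multiple integrals, arXiv:2609.11546.

[9] L. Diening, C. Kreuzer and E. Süli, Finite element approximation of steady flows of incompressible fluids with implicit power-law-like rheology, *SIAM J. Numer. Anal.* 51 (2013).

[10] J. Fischer and S. Neukamm, Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems, *Arch. Ration. Mech. Anal.* 242 (2021).

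[11] G. Geymonat, S. Müller and N. Triantafyllidis, Homogenization of nonlinearly elastic materials, microscopic bifurcation and macroscopic loss of rank-one convexity, *Arch. Ration. Mech. Anal.* 122 (1993).

[12] K. Koumatos and S. Spirito, Quasiconvex elastodynamics: weak-strong uniqueness for measure-valued solutions, *Comm. Pure Appl. Math.* 72 (2019).

[13] K. Koumatos and A. Vikelis, $\mathcal A$-quasiconvexity, Gårding inequalities and applications in PDE constrained problems in dynamics and statics, arXiv preprint (2020).

[14] J. Kristensen and G. Mingione, The singular set of Lipschitzian minima of multiple integrals, *Arch. Ration. Mech. Anal.* 184 (2007).

[15] J. L. Lewis, On very weak solutions of certain elliptic systems, *Comm. PDE* 18 (1993).

[16] K. Messaoudi and G. Michaille, Stochastic homogenization of nonconvex integral functionals, *RAIRO Modél. Math. Anal. Numér.* 28 (1994).

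[17] S. Müller, Homogenization of nonconvex integral functionals and cellular elastic materials, *Arch. Ration. Mech. Anal.* 99 (1987).

[18] S. Neukamm and M. Schäffner, Quantitative homogenization in nonlinear elasticity for small loads, *Arch. Ration. Mech. Anal.* 230 (2018).

[19] S. Neukamm and M. Schäffner, Lipschitz estimates and existence of correctors for nonlinearly elastic, periodic composites subject to small strains, *Calc. Var. PDE* 58 (2019).

[20] S. Neukamm, M. Schäffner and M. Varga, Quantitative stochastic homogenization of nonlinearly elastic, random laminates, arXiv preprint (2021).

[21] A. Rüland and A. Tribuzio, On the energy scaling behaviour of a singularly perturbed Tartar square, *Arch. Ration. Mech. Anal.* 243 (2022).

[22] K.-O. Widman, Hölder continuity of solutions of elliptic systems, *Manuscripta Math.* 5 (1971).
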